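\documentclass[11pt]{amsart}

\usepackage{amsfonts,amsmath,amssymb,amsthm}

\def\CC{{\mathbb C}}
\def\QQ{{\mathbb Q}}
\def\PP{{\mathbf P}}
\def\OO{{\mathcal O}}
\def\F{\mathcal{F}}
\def\rk{\operatorname{rk}}
\def\Alb{\operatorname{Alb}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{theoremalpha}{Theorem}
\renewcommand{\thetheoremalpha}{\Alph{theoremalpha}}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[Mumford-Tate groups and the Castelnuovo-de Franchis inequality]
{Mumford-Tate groups and the higher dimensional Castelnuovo-de Franchis inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\setlength{\parskip}{.1 in}

\section{Introduction}

By the theorem of Castelnuovo and de Franchis, a surface of general type with no fibration onto a curve of genus at least $2$ satisfies $\chi(\omega_X)\ge q(X)-2$. Pareschi and Popa \cite{pp} extended this to compact K\"ahler manifolds $X$ of any dimension $d$. Writing $q=q(X)$, they showed that
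\begin{equation}\label{ppineq}
\chi(\omega_X)\ge q-d
\end{equation}
when $X$ has maximal Albanese dimension and no higher irrational pencil. Here an \emph{irregular fibration} is a surjective morphism with connected fibers onto a normal variety $Y$, with $0<\dim Y<d$, whose smooth models have maximal Albanese dimension. It is a \emph{higher irrational pencil} if moreover their Albanese map is not surjective.

Abelian varieties and theta divisors show that (\ref{ppineq}) is optimal for $q\le d+1$. Our first result is that in all other cases, in the absence of irregular fibrations, the dimension can be removed from the inequality.

\begin{theoremalpha}\label{linear}
Let $X$ be a compact K\"ahler manifold of dimension $d\ge 3$, with no irregular fibrations and with $q\ge d+2$. Then
$$\chi(\omega_X)\ge q-1,$$
except possibly when $q=d+2$ is a power of $2$, in which case $\chi(\omega_X)\ge q-2$.
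\end{theoremalpha}

The value $q-1$ is attained in every dimension, by the $d$-th symmetric product of a very general curve of genus $d+2$. For surfaces the same statement is known: the case $q=5$ is due to Mendes Lopes-Pardini-Pirola \cite{mpp} and the case $q\ge 6$ to Du-Ling \cite{dl}, while Schoen's surfaces \cite{schoen} show that the exception does occur for $q=4$. In higher dimension Lazarsfeld and Popa \cite{lp} gave a second proof of (\ref{ppineq}) for manifolds with no irregular fibrations, and conjectured that stronger inequalities hold for large $q$.

The second result says that $\chi(\omega_X)$ is much larger than $q$ as soon as both the dimension and the codimension of the Albanese image are large.

\begin{theoremalpha}\label{growth}
Let $X$ be a compact K\"ahler manifold with no irregular fibrations, and set $e=\min\{d,\,q-d-1\}$. Let $N\ge 0$ and $1\le i\le e$ be integers with $4^{N+1}\le d$ and $2^{N+1}(i+1)\le q$. Then
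$$\chi(\omega_X)>\frac{q}{2^{N+2}}\binom{N+i-1}{N}.$$
In particular, as $e\to\infty$,
$$\chi(\omega_X)\ge q\cdot e^{(\frac14-o(1))\log_2 e}.$$
\end{theoremalpha}

The last assertion is obtained by taking $N=\lfloor\log_4e\rfloor-1$ and $i=\lfloor\sqrt e\rfloor$. For example when $q=2d$, where (\ref{ppineq}) gives $\chi(\omega_X)\ge d$, the Euler characteristic grows faster than any power of $d$.

The hypothesis of Theorems \ref{linear} and \ref{growth} is that of \cite{lp}. It holds for instance if $X$ has maximal Albanese dimension and $\Alb(X)$ is simple, but it is more restrictive than that of \cite{pp}. Under the original hypothesis we prove a binomial bound. (The torus $\Alb(X)$ in the statement is automatically an abelian variety.)

\begin{theoremalpha}\label{binomial}
Let $X$ be a compact K\"ahler manifold of maximal Albanese dimension, with $q>d$ and with no higher irrational pencil. If $r$ is the rank of the Hodge group of $\Alb(X)$, then
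$$\chi(\omega_X)\ge\binom{r-1}{d}.$$
\end{theoremalpha}

One has $r\le q$, with equality for a very general abelian variety, and also for every simple abelian variety of odd prime dimension (cf. \cite{ribet2}). When $r=q$ the bound $\binom{q-1}{d}$ is sharp for all $q>d$, again by symmetric products of curves.

As in \cite{lp}, we view $\chi(\omega_X)$ as the rank of a sheaf $\F$ on $\PP^{q-1}$, defined by the derivative complex of Green-Lazarsfeld. In the situation of Theorem \ref{linear} this is a non-split vector bundle, and bounding its rank in terms of $q$ alone is a problem of the same kind as Hartshorne's conjecture on bundles of small rank. The new ingredient is the rational structure on the cohomology of $X$. The Mumford-Tate group acts on $H^*(X,\CC)$ by algebra automorphisms, so $\F$ is equivariant under a maximal torus, even though this torus does not act on $X$. The torus may have rank only logarithmic in $q$. However, the conjugates of the Hodge cocharacter provide it with many one-parameter subgroups having just two weights on $H^1$, a fact used by Ribet \cite{ribet1} and Orr \cite{orr} to bound the rank of Mumford-Tate groups.

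In \S2 we restrict an equivariant bundle to the fixed subspace of such a subgroup, and follow its cohomology through the eigenbundles. In \S3 we iterate this. One outcome is a splitting criterion in rank less than $n-1$ on $\PP^n$ (Theorem \ref{splitting}). It should be compared with those of Kaneyama \cite{kaneyama} and Klyachko \cite{klyachko} for the full torus, and with that of Ilten-S\"u\ss\ \cite{is} for coordinate subtori, which also proceeds by induction on one-parameter subgroups. The three theorems are proved in \S4. The facts about split bundles that we need are collected in the Appendix.

\section{Equivariant bundles and their restriction to a fixed subspace}

Let $V$ be a $q$-dimensional representation of a complex algebraic torus $T$, and let $\PP(V)$ be the space of lines in $V$. A \emph{$T$-bundle} is a $T$-equivariant vector bundle on $\PP(V)$. A bundle $E$ \emph{splits} if it is a direct sum of line bundles, not necessarily equivariantly. We write $H^i_*(E)=\bigoplus_kH^i(E(k))$, and say that $E$ has \emph{inner cohomology} if $H^i_*(E)\ne0$ for some $2\le i\le q-3$.

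\begin{definition}
A \emph{cut} of $V$ is a decomposition $V=V'\oplus V''$, with dimensions $q'\ge q''\ge1$, together with a cocharacter $\lambda$ of $T$ acting with weight $0$ on $V'$ and weight $1$ on $V''$. The representation $V$ is \emph{binary} if some cocharacter $\mu$ acts on all of $V$ with weight $1$, and any two distinct weights of $V$ are separated by a cocharacter whose weights on $V$ lie in $\{0,1\}$. We denote by $m(V)$ the largest dimension of a weight space of $V$, and by $\rho(V)$ the smallest rank of a non-split $T$-bundle on $\PP(V)$ (infinite if there is none).
\end{definition}

Note that $\rho(V)\ge2$, and that subrepresentations of binary representations are binary. A binary representation with $\dim V>m(V)$ has a cut, since replacing $\lambda$ by $\mu\lambda^{-1}$ exchanges the two summands.

For the rest of this section we fix a cut and a $T$-bundle $E$. As $\lambda$ acts trivially on $\PP(V')$, we have
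$$E|_{\PP(V')}=\bigoplus_bE_b,$$
where $\lambda(z)$ acts on $E_b$ by $z^{-b}$. The non-zero $E_b$ are $T$-bundles on $\PP(V')$, which we call the \emph{pieces} of $E$.

Let $S'$ and $S''$ be the coordinate rings of $V'$ and $V''$, let $\tilde E$ be the pullback of $E$ to $V\setminus0$, and let $U=(V'\setminus0)\times V''$. For an affine open set $W\subset V'\setminus0$, the action of $\lambda$ makes $\Gamma(W\times V'',\tilde E)$ a finitely generated graded projective module over $\OO(W)\otimes S''$. Hence, as graded modules,
\begin{equation}\label{local}
\Gamma(W\times V'',\tilde E)\cong\bigoplus_b\Gamma(W,E_b)\otimes S''(-b).
\end{equation}
The submodules generated in degrees $\le b$ glue to subbundles $\tilde E_{\le b}$ of $\tilde E|_U$. These are stable under $T$ and under homotheties, and $\tilde E_{\le b}/\tilde E_{<b}$ is the pullback of $E_b$.

For $v\in V''$, the one-parameter group $z\cdot\lambda(z)^{-1}$ preserves $V'\times\{v\}$ and acts on it by homotheties of $V'$. Thus the restriction of $\tilde E$ to $(V'\setminus 0)\times\{v\}$ descends to a bundle $E^v$ on $\PP(V')$, with a filtration $E^v_{\le b}$ whose quotients are twists of the pieces. For $v=0$ this filtration is split. For $v\ne0$, on the other hand, $\tilde E$ is defined on the whole affine space $V'\times\{v\}$, where it corresponds to a graded free $S'$-module. Therefore
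\begin{equation}\label{fibers}
E^v\ \text{ is a direct sum of line bundles for all } v\ne0.
\end{equation}

\begin{lemma}\label{half}
We have $\rho(V)\ge q'$. In particular, if $V$ is binary and $q>m(V)$, then $\rho(V)\ge q/2$.
\end{lemma}
\begin{proof}
We may assume $q'\ge3$. If $\rk E<q'$, then by (\ref{fibers}) and Lemma \ref{subbundle} all the pieces of $E$ split. Since $H^1(U,\OO_U)=0$, the filtration shows that $\Gamma(U,\tilde E)$ is a free $S'\otimes S''$-module. By Hartogs' theorem this module is $H^0_*(E)$, so $E$ splits.
\end{proof}

The next statement is the main technical point. Its proof is in the spirit of the class inequality for differential modules (cf. \cite{abi}).

\begin{proposition}\label{chain}
Assume that $H^i_*(E)\ne0$, with $0<i<q-1$. Then there are pairwise distinct integers $b_j$, indexed by all $j$ with
$$i-q''\le j\le i\quad\text{and}\quad0\le j\le q'-1,$$
such that $H^j_*(E_{b_j})\ne0$. If $i\le q'-1$, they can be chosen so that $b_i<b_{i-1}<\cdots$.
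\end{proposition}
\begin{proof}
Serre duality replaces $(E,i,j)$ by $(E^\vee,q-1-i,q'-1-j)$ and preserves the range of indices. Since $q\le2q'$, we may therefore assume that $i\le q'-1$. The range is then $i-s\le j\le i$, where $s=\min\{i,q''\}$.

The complement of $U$ in $V\setminus0$ has codimension $q'$. Hence the restriction map $H^j_*(E)\to H^j(U,\tilde E)$ is bijective for $j<i$ and injective for $j=i$. It follows that the $S''$-modules $H^j(U,\tilde E)$ have finite length for $0<j<i$, and that $H^i(U,\tilde E)$ contains a class $\zeta\ne0$ killed by the irrelevant ideal $\mathfrak m\subset S''$.

Consider the \v Cech complex of $\tilde E$ for the cover of $U$ given by the coordinates of $V'$. By (\ref{local}) it is a bounded complex of graded free $S''$-modules, generated in finitely many degrees. Its reduction modulo $\mathfrak m$ computes $\bigoplus_bH^\bullet_*(E_b)$. After splitting off a contractible summand we obtain a complex $C$, computing $H^\bullet(U,\tilde E)$, with
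$$C^j=\bigoplus_bH^j_*(E_b)\otimes S''(-b)\quad\text{and}\quad dC^j\subseteq\mathfrak mC^{j+1}.$$
In particular $d$ sends a generator of degree $b$ into the submodule generated in degrees $<b$.

Let $b_i$ be the least degree of a generator of $C^i$. Given $b_j$, let $b_{j-1}$ be the least degree greater than $b_j$ of a generator of $C^{j-1}$. Assume, by contradiction, that this process stops at some $j_0>i-s$, so that $C^{j_0-1}$ is generated in degrees $\le b_{j_0}$. Define $D^j\subseteq C^j$ to be $C^j$ for $j<j_0$, the submodule generated in degrees $<b_j$ for $j_0\le j\le i$, and zero for $j>i$. For $j_0\le j\le i$ the module $D^{j-1}$ is generated in degrees $\le b_j$, so $D$ is a subcomplex. The quotient $\bar C=C/D$ is a complex of free modules which vanishes in cohomological degrees $<j_0$. Since $D^i=0$, the map $H^i(C)\to H^i(\bar C)$ is injective.

Let $\mathfrak a\subset S''$ be the ideal generated by $s$ of the variables, and consider the local cohomology spectral sequence
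$$H^p_{\mathfrak a}(H^j(C))\Rightarrow H^{p+j}_{\mathfrak a}(C).$$
The differentials starting from $\zeta\in H^0_{\mathfrak a}(H^i(C))$ land in subquotients of $H^p_{\mathfrak a}(H^{i-p+1}(C))$, with $2\le p\le s$. These vanish, because $0<i-p+1<i$. So $\zeta$ comes from $H^i_{\mathfrak a}(C)$. But $H^p_{\mathfrak a}(S'')=0$ for $p\ne s$, hence
$$H^i_{\mathfrak a}(\bar C)=H^{i-s}\big(\bar C\otimes_{S''}H^s_{\mathfrak a}(S'')\big)=0.$$
Thus $\zeta$ maps to zero in $H^i(\bar C)$, a contradiction.
\end{proof}

\section{Lower bounds for the rank of an equivariant bundle}

In view of Theorem \ref{kpr}, the main issue is to bound the rank of bundles with inner cohomology.

\begin{proposition}\label{three}
Let $E$ be a $T$-bundle on $\PP(V)$ with inner cohomology, and fix a cut with $2\rho(V')\ge q'$. Then one of the following holds:

\noindent(a) At least three pieces of $E$ are non-split.\\
(b) $\rk E\ge q-1$.\\
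(c) $q'=q''\in\{3,4\}$, $\rk E=q-2$, and all pieces have rank at most $2$.
\end{proposition}
\begin{proof}
If $q''=1$, then (b) holds by Lemma \ref{half}, so let $q''\ge2$. After dualizing if necessary, $H^i_*(E)\ne0$ for some $2\le i\le(q-1)/2$; in particular $i\le q'-1$. Take pieces $E_{b_j}$ as in Proposition \ref{chain}. Those with $0<j<q'-1$ are non-split.

If $i=q'-1$, then $q''\ge q'-1$ and all the indices $0\le j\le q'-1$ occur. For $q'\ge5$ this gives (a). For $q'\in\{3,4\}$ it gives $\rk E\ge2q'-2\ge q-2$, and either (b) or (c) holds. If $3\le i\le q'-2$, the indices $i,i-1,i-2$ give (a).

We are left with the case $i=2$, $q'\ge4$. Here $b_2<b_1<b_0$, and we may assume that $E_{b_2}$ and $E_{b_1}$ are the only non-split pieces. If $q'=4$ and there is a piece $E_b$ with $b<b_2$, then $\rk E\ge1+2+2+1$, and again (b) or (c) holds. So we assume that $q'\ge5$ or that there is no such piece. In what follows we ignore shifts in the grading of $S'$-modules.

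Split bundles on $\PP(V')$ have no $H^1_*$ or $H^2_*$, and no $H^3_*$ if $q'\ge5$. Hence for all $v\in V''$ we have isomorphisms
$$H^2_*(E^v_{<b_1})\cong H^2_*(E^v_{\le b_2})\cong H^2_*(E_{b_2}).$$
The inclusion $E^v_{<b_1}\subset E^v_{\le b_1}$ thus has a connecting homomorphism
$$\delta_v:H^1_*(E_{b_1})\longrightarrow H^2_*(E_{b_2}).$$
The same construction can be performed over $U$, so $\delta_v$ depends polynomially on $v$. Moreover $\delta_0=0$. For $v\ne0$, (\ref{fibers}) gives $H^1_*(E^v/E^v_{<b_1})\cong H^2_*(E^v_{<b_1})$. The bundle $P^v=E^v/E^v_{\le b_1}$ splits, being an iterated extension of split bundles. We obtain an exact sequence of $S'$-modules
$$H^0_*(P^v)\longrightarrow H^1_*(E_{b_1})\overset{\delta_v}{\longrightarrow}H^2_*(E_{b_2})\longrightarrow0\qquad(v\ne0),$$
whose first term is free, of rank $p=\sum_{b>b_1}\rk E_b$.

Now reduce modulo the irrelevant ideal of $S'$. This gives linear maps $\bar\delta_v:\CC^a\to\CC^{a'}$, with $a'\ge1$ and $a-a'\le p$, which fail to be surjective exactly at $v=0$. A non-empty degeneracy locus of this type has codimension at most $a-a'+1$, so $p\ge q''-1$. Therefore
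$$\rk E\ge2\rho(V')+q''-1\ge q-1.$$
\end{proof}

\begin{theorem}\label{splitting}
Let $V$ be binary, with $m(V)\le4$ or $4m(V)<q$. Then every non-split $T$-bundle $E$ on $\PP(V)$ has rank at least $q-2$. If equality holds and $E$ has inner cohomology, then $q\in\{6,8\}$, and for every cut $q'=q''$ and all pieces have rank at most $2$.
\end{theorem}
\begin{proof}
The statement is trivial for $q\le4$, and by Theorem \ref{kpr} we may assume that $E$ has inner cohomology. Choose any cut of $V$.

Suppose first that $m(V)\le4$. By induction on $q$ we have $\rho(V')\ge\max\{2,q'-2\}\ge q'/2$, so Proposition \ref{three} applies. Only case (a) needs discussion. In that case $\rk E\ge3\max\{2,q'-2\}$, which is at least $q-1$ unless $q'=q''=4$. If $q'=q''=4$, then $\rk E\ge6=q-2$, and equality means that there are three pieces, all of rank $2$.

Suppose now that $m(V)\ge5$, so that $q>4m(V)\ge20$. Let $W$ be the larger summand of a cut of $V'$. Then $\dim W\ge q'/2\ge q/4>m(V)$, so $2\rho(W)\ge\dim W$ by Lemma \ref{half}. Proposition \ref{three} and Theorem \ref{kpr}, applied to $V'$, give
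$$\rho(V')\ge\min\{q'-2,\,3\rho(W)\}\ge3q'/4.$$
Applying Proposition \ref{three} to $V$, we get $\rk E\ge\min\{q-1,\,9q/8\}=q-1$.
\end{proof}

Cohomology closer to the middle forces a much larger rank.

\begin{theorem}\label{polynomial}
Let $V=V_0\supset V_1\supset\dots\supset V_\ell=W$, where $V_a$ is the summand $V'$ of a cut of $V_{a-1}$. Put $k_a=\dim V_{a-1}/V_a$, assume $n=\dim W\ge3$, and write
$$\sum_jp_jt^j=(t+t^2+\dots+t^{n-2})\prod_{a=1}^{\ell}(1+t+\dots+t^{k_a}).$$
If $E$ is a $T$-bundle on $\PP(V)$ with $H^i_*(E)\ne0$, then $\rk E\ge p_i\,\rho(W)$.
\end{theorem}
\begin{proof}
We have $p_i=0$ unless $0<i<q-1$, so the case $\ell=0$ is clear. In general let $p'_j$ be the coefficients attached to the chain starting from $V_1$. Then $p_i=\sum_{j=i-k_1}^ip'_j$. Proposition \ref{chain} attaches to the non-zero terms of this sum distinct pieces $E_{b_j}$ with $H^j_*(E_{b_j})\ne0$. By induction on $\ell$ we have $\rk E_{b_j}\ge p'_j\,\rho(W)$.
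\end{proof}

\section{The holomorphic Euler characteristic and the Mumford-Tate group}

In this section $X$ is a compact K\"ahler manifold of maximal Albanese dimension, with no higher irrational pencil and with $c:=q-d>0$. This covers all three theorems, since an irregular manifold with no irregular fibrations has maximal Albanese dimension. We write $a:X\to A$ for the Albanese map, and
$$B^k=H^0(X,\Omega^k_X),\qquad V=B^1.$$

The manifold $X$ is projective. Indeed, let $K$ be the identity component of the stabilizer of $a(X)$. Then $a(X)/K$ is a proper subvariety generating $A/K$. If $K\ne0$, the Stein factorization of $X\to a(X)/K$ is a higher irrational pencil. So $K=0$, and $a(X)$ is of general type by Ueno's theorem (\cite{ueno}, Theorem 10.9). Hence $X$ is both Moishezon and K\"ahler.

We will also use Catanese's generalization of the Castelnuovo-de Franchis Lemma (\cite{catanese}, Theorem 1.14). In the absence of higher irrational pencils, it says that
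\begin{equation}\label{wedge}
\omega_1\wedge\dots\wedge\omega_k\ne0\ \text{ in }B^k,\ \text{ for all linearly independent }\omega_1,\dots,\omega_k\in V,\ k\le d.
\end{equation}

\noindent
{\bf The torus action.}
Let $\mu$ be the cocharacter acting by $z^k$ on $H^{k,l}(X)$. The Mumford-Tate group $G$ of $H^*(X,\QQ)$ is the smallest algebraic subgroup of $GL(H^*(X,\QQ))$, defined over $\QQ$, whose complex points contain the image of $\mu$. It is connected and reductive. It acts by graded algebra automorphisms, because $\mu$ does and the cup product is defined over $\QQ$. Fix a maximal torus $T\subset G_\CC$ containing the image of $\mu$. Since $T$ commutes with $\mu$, it acts on the graded algebra $\bigoplus_kB^k$.

The torus $T$ is conjugate to a maximal torus defined over $\QQ$. Let $\Gamma$ be the group generated by the Weyl group and the Galois group of the latter, transported to the characters and cocharacters of $T$. It preserves the weights of each $H^k(X,\CC)$, counted with multiplicity. Therefore
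\begin{equation}\label{level}
\text{every }\lambda\in\Gamma\mu\text{ acts on }H^k(X,\CC)\text{ with weights in }[0,k].
\end{equation}
By the minimality of $G$, the orbit $\Gamma\mu$ spans the rational cocharacter space of $T$ (cf. \cite{orr}, proof of Proposition 3.1). Hence \emph{$V$ is binary}. A cut of $V$ given by $\lambda$ or by $\mu\lambda^{-1}$, with $\lambda\in\Gamma\mu$, will be called a \emph{Hodge cut}. One exists whenever $m(V)<q$.

Let $\Omega$ be the set of weights of $H^1(X,\CC)$, and $\Omega_V=\{w\in\Omega\mid\langle w,\mu\rangle=1\}$ the set of weights of $V$. The group $G$ preserves a polarization on $H^1$ up to a character $\nu$ defined over $\QQ$. So $w\mapsto\nu-w$ is an involution of $\Omega$ preserving multiplicities, and
\begin{equation}\label{antipode}
\langle\nu-w,\lambda\rangle=1-\langle w,\lambda\rangle\quad\text{for all }\lambda\in\Gamma\mu.
\end{equation}

Finally we recall the multiplicities. By a result of Serre \cite{serre}, the irreducible constituents of $H^1(X,\CC)$ are minuscule, so the multiplicity of a weight is that of the unique constituent containing it (cf. \cite{orr}, proof of Corollary 3.2). Write $A\sim\prod A_j^{e_j}$, with the $A_j$ simple and pairwise non-isogenous, of dimension $g_j$. Let $k_j^2$ be the dimension of ${\rm End}(A_j)\otimes\QQ$ over its center. Then the weights coming from $A_j$ have multiplicity $e_jk_j$. The dimension over $\QQ$ of the division algebra ${\rm End}(A_j)\otimes\QQ$ divides $2g_j$, and $k_j\le2$ when the center is $\QQ$ (\cite{mumford}, \S21). Hence
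\begin{equation}\label{albert}
k_j^2\mid2g_j,\qquad\text{and}\qquad k_j^2\le g_j\ \text{ if }g_j\ge3.
\end{equation}

\begin{proof} \emph{(of Theorem \ref{binomial}).}
We may assume $r>d$. By \cite{gl1}, Theorem 1 and \cite{gl2}, Theorem 0.1 and Corollary 3.3, the complex $(B^\bullet,\omega\wedge)$ is exact in degrees $<d$ for all $\omega\in V$ outside a finite union of hyperplanes. For such $\omega$ we have $\chi(\omega_X)=\dim B^d/(\omega\wedge B^{d-1})$.

Let $\omega_1,\dots,\omega_q$ be a basis of $T$-eigenvectors of $V$, with coordinates $y_1,\dots,y_q$. For $I\subseteq\{1,\dots,q\}$ with $|I|=d$, put $\omega_I=\bigwedge_{j\in I}\omega_j$ and $y^I=\prod_{j\in I}y_j$. Let $x\in X$ be a general point, and let $L\subset V$ be the $c$-dimensional space of forms vanishing at $x$. By (\ref{wedge}) we have $\omega_I(x)\ne0$ for all $I$, so any $c$ of the coordinates restrict to a basis of $L^\vee$. Also by (\ref{wedge}), each of the hyperplanes above surjects onto the cotangent space at $x$, and so does not contain $L$. We can therefore choose $\omega\in L$ outside these hyperplanes and with all coordinates non-zero. We rescale the basis so that $\omega=\sum\omega_j$.

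The image of $T$ in $GL(H^1)$ has dimension $r+1$, and its characters are generated by $\Omega_V$ and $\nu$. Hence $\dim T\omega\ge r$, and the non-empty set $Y=T\omega\cap L$ has dimension at least $r-d$. If $y=t\omega\in Y$, the functional $\alpha\mapsto(t\alpha)(x)$ on $B^d$ vanishes on $\omega\wedge B^{d-1}$, and it sends $\omega_I$ to $y^I\omega_I(x)$. Thus $\chi(\omega_X)$ is at least the dimension of the space of functions on $Y$ spanned by the $y^I$.

These monomials span ${\rm Sym}^dL^\vee$. Indeed, consider the $\binom{q-1}{d}=\dim{\rm Sym}^dL^\vee$ sets $I\subseteq\{2,\dots,q\}$. For each of them, the $c-1$ coordinates indexed by $\{2,\dots,q\}\setminus I$ cut out a line in $L$. On this line $y^I$ is the only one of these monomials which is non-zero, so they are linearly independent. Finally, some $r-d$ linear forms are algebraically independent on a component of $Y$. The $\binom{r-1}{d}$ monomials of degree $d$ in them are linearly independent on $Y$.
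\end{proof}

\noindent
{\bf The BGG bundle.}
From now on $X$ has no irregular fibrations, $d\ge3$ and $c\ge2$. Then $g_j\ge d$ for all $j$, since otherwise $X\to A_j$ would give an irregular fibration. By (\ref{albert}) we have $e_jk_j\le e_jg_j/\sqrt{g_j}$, and so
\begin{equation}\label{multiplicity}
m(V)\le q/\sqrt d.
\end{equation}
By \cite{lp}, Theorem A(ii) and Hodge symmetry, wedge product defines an exact sequence on $\PP(V)$
\begin{equation}\label{bgg}
0\to B^0\otimes\OO(-d)\to B^1\otimes\OO(-d+1)\to\dots\to B^d\otimes\OO\to\F\to0,
\end{equation}
where $\F$ is a vector bundle of rank $\chi(\omega_X)$. The sequence is $T$-equivariant, so $\F$ is a $T$-bundle. After twisting by $\OO(-c)$, the only term of the resolution with non-zero cohomology is $B^0\otimes\OO(-q)$. Hence
\begin{equation}\label{nonvanishing}
H^{c-1}(\F(-c))\ne0.
\end{equation}
In particular $\F$ does not split.

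\begin{proof} \emph{(of Theorem \ref{growth}).}
The hypotheses give $d\ge4$ and $c\ge2$, and (\ref{multiplicity}) gives $m(V)\le q/2^{N+1}$. Starting from $V$, pass repeatedly to the larger summand of a cut. Group the steps into blocks, a block ending as soon as the dimension has dropped by at least $i$ within it. If a block starts in dimension $n_0$, all dimensions reached in it are at least $(n_0-i+1)/2$. Inductively, all dimensions reached in the first $N$ blocks are at least
$$q/2^N-i+1\ge q/2^{N+1}+2>m(V).$$
So the required cuts exist and $N$ blocks can be completed. The resulting subspace $W$ has $\dim W\ge i+3$, and $\rho(W)>q/2^{N+2}$ by Lemma \ref{half}.

The polynomial $\sum p_jt^j$ of Theorem \ref{polynomial} is a product of symmetric unimodal polynomials with non-negative coefficients. It is therefore unimodal and symmetric, about $(q-1)/2$. Since $(c-1)+d=q-1$, we get $p_{c-1}=p_e\ge p_i$. The product of the factors from one block dominates $1+t+\dots+t^i$ coefficientwise, and the first factor dominates $t+\dots+t^i$. Hence $p_i$ is at least the coefficient of $t^{i-1}$ in $(1-t)^{-N-1}$, which is $\binom{N+i-1}{N}$. We conclude by (\ref{nonvanishing}) and Theorem \ref{polynomial}.
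\end{proof}

For Theorem \ref{linear} we need two more lemmas. The first is an analogue of (\ref{ppineq}) for the individual pieces of $\F$. The use of Le Potier vanishing for this purpose goes back to Ein \cite{ein}.

\begin{lemma}\label{pieces}
For a Hodge cut and $0\le b\le\min\{d-1,q''\}$, the eigenbundle of weight $b$ in $\F|_{\PP(V')}$ has rank at least $q'-d+b$.
\end{lemma}
\begin{proof}
Call this bundle $M$ and put $\ell=d-b\ge1$. We may assume $\ell<q'$. Let $B^k_b$ be the weight $b$ part of $B^k$. By (\ref{level}) it vanishes for $k<b$, while $B^b_b\ne0$ by (\ref{wedge}) applied to forms in $V''$. The weight $b$ part of the restriction of (\ref{bgg}) is thus an exact sequence
$$0\to B^b_b\otimes\OO(-\ell)\to\dots\to B^d_b\otimes\OO\to M\to0.$$
As above it gives $H^{q'-1-\ell}(M(\ell-q'))\ne0$. Since $M(\ell)$ is ample, Theorem \ref{lepotier} implies $\rk M\ge q'-\ell$.
\end{proof}

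\begin{lemma}\label{power}
Assume that $c=2$, that $\F$ has no inner cohomology, and that $\rk\F\le q-2$. Then $q$ is a power of $2$.
\end{lemma}
\begin{proof}
We first show that $\bigwedge^jV\to B^j$ is bijective for $j\le d-2$ and injective for $j=d-1$. Let $Z_j$ be the cokernel of $B^{j-1}\otimes\OO(-1)\to B^j\otimes\OO$, so that $Z_d=\F$. The sequences
$$0\to Z_{j-1}(-1)\to B^j\otimes\OO\to Z_j\to0$$
give $H^{q-2}_*(Z_j)\cong H^j_*(\F)=0$ for $2\le j\le d-1=q-3$. Fix such a $j$, and assume bijectivity in degrees $<j$. Then $Z_{j-1}=\bigwedge^{j-1}Q$, where $Q$ is the universal quotient bundle. Twisting by $\OO(-q)$ and comparing with the Koszul complex, we obtain an exact sequence
$$0\to H^{q-2}(Z_j(-q))\to\textstyle\bigwedge^jV\to B^j\to H^{q-1}(Z_j(-q))\to0.$$
The first term is zero. The last is isomorphic to $H^{q-2}(Z_{j+1}(1-q))$, which is zero if $j\le d-2$. The claim follows by induction.

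Hence $u=\dim B^{d-1}-\binom{q}{d-1}\ge0$, and the total Chern class of $\F$ is that of $\bigwedge^dQ$ multiplied by $(1-h)^{-u}$, with $h$ the hyperplane class. As $\bigwedge^dQ$ is globally generated and $c_{q-1}(\F)=0$, we must have $u=0$. Comparing the ranks of $\F$ and $\bigwedge^dQ$ now gives $\dim B^d<\binom qd$. So the kernel of $\bigwedge^dV\to B^d$ contains a $T$-eigenvector $\xi\ne0$.

Suppose that $\xi=\omega\wedge\beta$ with $\omega\in V$. Then $\beta\in\bigwedge^{d-1}V=B^{d-1}$ is killed by $\omega$ in $B^d$, so it is divisible by $\omega$ by the exactness of (\ref{bgg}). This would give $\xi=0$. It follows that the skew form $(\omega,\eta)\mapsto\omega\wedge\eta\wedge\xi\in\bigwedge^qV$ is non-degenerate. Since it is a $T$-eigenvector, there is a character $\tau$ such that $w\mapsto\tau-w$ preserves $\Omega_V$.

For $\lambda\in\Gamma\mu$ consider the function $\epsilon_\lambda=2\langle\,\cdot\,,\lambda\rangle-1:\Omega\to\{\pm1\}$. Let $\epsilon_1=\epsilon_\mu,\epsilon_2,\dots,\epsilon_s$ be representatives of these functions up to sign. They embed $\Omega$ in $\{\pm1\}^s$, and by (\ref{antipode}) the image is stable under changing all signs. For $j>1$ the function $\epsilon_j=\epsilon_\lambda$ is therefore non-constant on $\Omega_V$. This forces $\langle\tau,\lambda\rangle=1$, so $w\mapsto\tau-w$ changes all coordinates except the first. Combining the two symmetries, $\Omega$ is stable under changing the sign of the first coordinate alone. Now $\Gamma$ preserves $\Omega$ and permutes the coordinates transitively up to sign, so the same holds for every coordinate. Thus $|\Omega|=2^s$.

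Since $q=d+2<2d$, the abelian variety $A$ is simple. All weights then have the same multiplicity $k$, and $2q=2^sk$. By (\ref{albert}) $k^2$ divides $2q$, so $k$ divides $2^s$.
\end{proof}

\begin{proof} \emph{(of Theorem \ref{linear}).}
By (\ref{multiplicity}) there exists a Hodge cut. Assume first that $q\ge\max\{2d,9\}$, so that $q'\ge\max\{d,5\}$. If $q''\le d-1$, Lemma \ref{pieces} for $b=q''$ and $b=q''-1$ gives $\chi(\omega_X)\ge2c-1\ge q-1$. Otherwise we sum over $0\le b\le d-1$ and get
$$\chi(\omega_X)\ge dq'-\binom{d+1}{2}\ge2q'-1\ge q-1.$$
The middle inequality follows from $q'\ge5$ if $d\le4$, and from $q'\ge d$ if $d\ge5$.

In the remaining cases Theorem \ref{splitting} applies. Indeed, if $q\le8$ then $m(V)\le4$ by (\ref{multiplicity}). If $q<2d$ then $A$ is simple, so $m(V)^2\le q$, which implies $m(V)\le4$ or $4m(V)<q$. We conclude that $\chi(\omega_X)\ge q-2$. Assuming that equality holds, we have to show that $c=2$ and that $q$ is a power of $2$.

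If $\F$ has no inner cohomology, then $c=2$ by (\ref{nonvanishing}), since $c-1\le q-4$. In this case Lemma \ref{power} applies. If $\F$ has inner cohomology, then by Theorem \ref{splitting} we have $q\in\{6,8\}$, all cuts have $q'=q''$, and all pieces have rank at most $2$. For $q=8$ and $d\le5$, Lemma \ref{pieces} with $b=d-1$ would give a piece of rank at least $3$. So $q=8$ forces $c=2$.

It remains to exclude $q=6$. Here $m(V)\le2$, by (\ref{albert}) and $g_j\ge3$. Hence there are $\lambda_1,\lambda_2\in\Gamma\mu$ defining two different partitions of an eigenbasis of $V$ into two triples. They take the same value on $2$ or $4$ of the six weights of $V$, counted with multiplicity. By (\ref{antipode}) they agree on $4$ or $8$ of the twelve weights of $H^1$. Choose $\gamma\in\Gamma$ with $\gamma\lambda_1=\mu$. Then $\gamma\lambda_2$ agrees with $\mu$ on $4$ or $8$ weights of $H^1$, and so on $2$ or $4$ weights of $V$. This gives a cut with $q'=4$ and $q''=2$, a contradiction.
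\end{proof}

\section{Further results and remarks}

\noindent
{\bf A variant.}
By \cite{lp}, \S1, the sequence (\ref{bgg}) resolves a vector bundle as soon as $0$ is an isolated point of the cohomological support loci $V^i(\omega_X)$ for all $i>0$. Theorem \ref{splitting} therefore gives $\chi(\omega_X)\ge q-2$ for every projective manifold with this property and with $q\ge d+2$, provided that $\max_je_jk_j$ is at most $4$ or less than $q/4$. This allows $\Alb(X)$ to have factors of small dimension.

\noindent
{\bf Optimality.}
We do not know whether the exception in Theorem \ref{linear} occurs for any $q\ge8$. For $q\ge16$, the proof of Lemma \ref{power} shows that the Albanese image of an example would be coisotropic of codimension $2$ for a holomorphic symplectic form on a simple abelian variety. This is the geometry of Schoen's surfaces. Those surfaces also show that $r$ cannot be replaced by $q$ in Theorem \ref{binomial}, since they have $\chi(\omega_X)=2<\binom32$.

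We do not claim that the growth rate in Theorem \ref{growth} is optimal; for symmetric products of curves $\chi(\omega_X)$ is at least exponential in $e$. Nor do we know whether Theorems \ref{linear} and \ref{growth} hold assuming only the absence of higher irrational pencils. In that generality $\F$ need not be locally free. Moreover $\Alb(X)$ may be a power of an elliptic curve, in which case $T$ acts trivially on $\PP(V)$.

\section{Appendix: split bundles on projective space}

For a trivial bundle $E$, the following Lemma is a theorem of Tango \cite{tango}. The general case may well be known, and we include a proof for completeness.

\begin{lemma}\label{subbundle}
Let $0\to M\to E\to M'\to0$ be an exact sequence of vector bundles on $\PP^n$, where $E$ is a direct sum of at most $n$ line bundles. Then the sequence splits, and $M$ and $M'$ are direct sums of line bundles.
\end{lemma}
\begin{proof}
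By the Krull-Schmidt theorem it suffices to split the sequence. We use induction on $\rk E$. After twisting, $E=\OO\oplus E_1$; let $\phi:E\to\OO$ be the projection and $s$ the section $(1,0)$. If $E_1\to M'$ is surjective, it has a section by induction and we are done.

Otherwise $\phi|_M$ has a non-empty zero locus $Z$, of codimension at most $\rk M$. Let $Z'$ be the zero locus of the image of $s$ in $M'$. It is disjoint from $Z$, because $\phi(s)=1$. If non-empty it would have codimension at most $\rk M'$, which is impossible as $\rk M+\rk M'\le n$. So $Z'$ is empty, and $M$ maps isomorphically onto a subbundle of $E/\OO s=E_1$. By induction there is a retraction $E_1\to M$, and hence a retraction $E\to M$.
\end{proof}

\begin{theorem}[Mohan Kumar-Peterson-Rao, \cite{kpr}, Theorem 1]\label{kpr}
Let $E$ be a vector bundle on $\PP^n$ with $H^i_*(E)=0$ for all $1<i<n-1$. If $\rk E<n-1$, then $E$ splits.
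\end{theorem}

\begin{theorem}[Le Potier, cf. \cite{positivity}, Theorem 7.3.5]\label{lepotier}
If $E$ is an ample vector bundle on $\PP^n$, then $H^i(E(-n-1))=0$ for all $i\ge\rk E$.
\end{theorem}

\end{document}
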